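\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fr}{\mathbb{F}}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Undecidability of Lagrangian concordance]{Lagrangian concordance and Legendrian isotopy of $2$--spheres are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Legendrian $2$--sphere $\Lambda_1$ in the standard contact $\R^5$ such that no algorithm decides whether a given Legendrian sphere is Lagrangian concordant to $\Lambda_1$, and none decides whether it is Legendrian isotopic to $\Lambda_1$. Both relations are then undecidable in $\R^{2n+1}$ for every $n\geq2$. For isotopy this range is optimal, since Legendrian knots in $\R^3$ can be compared algorithmically.
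\end{abstract}
\maketitle

\section{Introduction}

The standard contact structure on $\R^{2n+1}$ is the kernel of $\alpha=dz-\sum y_i\,dx_i$. An $n$--dimensional submanifold is \emph{Legendrian} if $\alpha$ vanishes on it. Besides Legendrian isotopy, closed Legendrian submanifolds are compared by the following relation, which Chantraine introduced for knots in \cite{Cha}.

\begin{defn}
Let $\Lambda^-$ and $\Lambda^+$ be closed connected Legendrian submanifolds.
\begin{enumerate}
\item An \emph{exact Lagrangian cobordism} from $\Lambda^-$ to $\Lambda^+$ is a properly embedded exact Lagrangian in $(\R\times\R^{2n+1},d(e^t\alpha))$ which, outside a compact set, is the union of $(-\infty,-T)\times\Lambda^-$ and $(T,\infty)\times\Lambda^+$.
\item It is a \emph{Lagrangian concordance} if it is diffeomorphic to $\R\times\Lambda^-$. We then write $\Lambda^-\prec\Lambda^+$.
\end{enumerate}
\end{defn}

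Chantraine showed that isotopy implies concordance and that concordance preserves the classical invariants. He also proposed contact homology as a source of finer obstructions. The general problem is to determine when $\Lambda^-\prec\Lambda^+$. For knots the relation is now known to be neither symmetric \cite{Cha2} nor antisymmetric \cite{DRG2}. Concordance from the unknot has been related to quasipositivity \cite{MT}, whose decision problem is studied in \cite{KR}. Legendrian isotopy of knots is decidable, by a theorem of Dynnikov and Prasolov \cite{DP}.

Our main result is that, one dimension higher, neither relation admits an effective classification.

\begin{Thm}\label{main}
There is a Legendrian $2$--sphere $\Lambda_1\subset\R^5$ for which none of the following questions about a given Legendrian $2$--sphere $\Lambda\subset\R^5$ can be decided by an algorithm.
\begin{enumerate}
\item Is $\Lambda$ Legendrian isotopic to $\Lambda_1$?
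\item Does $\Lambda\prec\Lambda_1$ hold?
\item Is there an exact Lagrangian cobordism from $\Lambda$ to $\Lambda_1$?
\end{enumerate}
The same holds in $\R^{2n+1}$ for every $n\geq3$, with $S^2\times S^{n-2}$ in place of $S^2$.
\end{Thm}

The way in which $\Lambda$ is given is specified in Section \ref{effective}. All Legendrian $2$--spheres in $\R^5$ are smoothly, and even formally, isotopic. The phenomenon therefore belongs entirely to contact topology.

Fix a group $G=\langle x,y\mid R_1,\dots,R_k\rangle$ with unsolvable word problem \cite{Rot}. To each word $w$ in $x^{\pm1},y^{\pm1}$ we associate a Legendrian sphere $\Lambda_w$, and $\Lambda_1$ is the sphere of the empty word. Theorem \ref{main} rests on two statements. The first is proved in Section \ref{spheres}.

\begin{Thm}\label{yes}
If $w=1$ in $G$, then $\Lambda_w$ is Legendrian isotopic to $\Lambda_1$.
\end{Thm}

The second concerns the ring $LCH(\Lambda)$, the homology of the Chekanov--Eliashberg algebra over $\Z/2$. It is proved in Section \ref{properties}.

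\begin{Thm}\label{no}
The equation $ab+ba=1$ has a solution in $LCH(\Lambda_w)$ if and only if $w=1$ in $G$.
\end{Thm}

We deduce Theorem \ref{main} in Section \ref{applications}. Our method does not apply to knots in $\R^3$, and we do not settle whether their Lagrangian concordance is decidable.

The closest earlier results are those of Seidel \cite{Sei} and McLean \cite{McL}, who proved undecidability for Liouville and contact manifolds of large dimension. Seidel encodes a group in the fundamental group of a Lagrangian, and then simplifies the ambient topology by handles which Floer theory does not see. We borrow the second step. The first is unavailable in our dimension, since $3$--manifold groups have solvable word problem.

We replace it by a flat surface bundle over the cotangent bundle of a closed surface, whose monodromy group is Mihailova's subgroup \cite{Mih} of a product of two free groups. Lagrangian discs can be moved around the base, and their isotopy problem becomes a membership problem for this subgroup. Mihailova's subgroup was used in a related way, for Hurwitz equivalence, by Liberman and Teicher \cite{LT}. To pass from discs to a single sphere in $\R^5$ we use Lazarev's handle slides \cite{Laz1,Laz2} and Murphy's $h$--principle \cite{Mur}.

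\section{Preliminaries}

We recall what we need from Floer theory in Section \ref{floer} and prove two statements on Legendrian spheres in Section \ref{flex}. The following conventions hold throughout.
\begin{itemize}
\item Floer groups have coefficients in $\Z/2$. Ordinary homology has coefficients in $\Z$ unless others are indicated.
\item We identify $\R^5$ with the complement of a point in the standard contact $S^5$. Contactomorphisms preserve coorientations.
\item A Legendrian link is \emph{loose} if each component is loose, in the sense of \cite{Mur}, in the complement of the others.
\item $V\cup h_S$ is the result of attaching Weinstein handles to a Liouville domain $V$ along a link of spheres $S\subset\del V$.
\end{itemize}

\subsection{Wrapped Floer cohomology}\label{floer}

Let $X$ be a Liouville domain of dimension $6$, and let $D,D'$ be Lagrangian discs with Legendrian boundary. The wrapped Floer cohomology $HW(D,D')$ splits over the homotopy classes of paths from $D$ to $D'$, and the product respects this splitting. We call an element of one summand \emph{homogeneous}. If no Reeb chord of $\del D$ is trivial in $\pi_1(X,D)$, the summand of $HW(D,D)$ of the trivial class is $H^*(D;\Z/2)=\Z/2$, generated by the unit.

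We use four known results.

\begin{enumerate}
\item[(F1)] An exact Lagrangian cobordism from $\Lambda^-$ to $\Lambda^+$ induces a unital ring homomorphism $LCH(\Lambda^+)\to LCH(\Lambda^-)$ \cite{Ekh,EHK}.

\item[(F2)] If $E$ is the cocore of the handle in $B^6\cup h_\Lambda$, then $LCH(\Lambda)\cong HW(E,E)$ as unital rings \cite{BEE,EL}.

\item[(F3)] Wrapped Floer cohomology of given Lagrangians, with its product, is unchanged when handles are attached away from their boundaries, provided that the handles are subcritical or attached along a loose link. Indeed Viterbo restriction is the quotient by the new Lagrangian cocores \cite{GPS2}, and cocores of loose handles are zero objects. A boundary connected sum along an isotropic arc is isomorphic to the direct sum of its summands \cite{GPS2}.

\item[(F4)] The open--closed map $HW(D,D)\to SH(X)$ sends the unit to the image of $[D]$ under the natural map $H_3(X,\del X;\Z/2)\to SH(X)$. It takes the same value on $fg$ and $gf$ for $f\in HW(D,D')$ and $g\in HW(D',D)$ \cite{Abo,GPS1}.
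\end{enumerate}

If no closed Reeb orbit is contractible in $X$, the natural map in (F4) is an isomorphism onto the summand of contractible loops. This gives the following.

\begin{Lem}\label{classes}
Suppose that no closed Reeb orbit of $\del X$ is contractible in $X$. If $D$ and $D'$ are isomorphic in the wrapped Fukaya category, then $[D]=[D']$ in $H_3(X,\del X;\Z/2)$. \qed
\end{Lem}

\subsection{Legendrian spheres in dimension five}\label{flex}

Homotopic embeddings of $S^2$ in a simply connected $5$--manifold are smoothly isotopic \cite{Hae}. Murphy's theorem takes a simple form in this dimension.

\begin{Lem}\label{loose}
In a contact $5$--manifold, two loose links of spheres which are smoothly isotopic are Legendrian isotopic. A smooth link of $2$--spheres on which $c_1$ vanishes is isotopic to a loose Legendrian link.
\end{Lem}

\begin{proof}
By \cite{Mur} (see also \cite[Chapter 7]{CE}), each formal Legendrian isotopy class contains a loose link, unique up to Legendrian isotopy. A formal Legendrian structure on an embedded sphere is a section of a bundle whose fibre $P$ is the homotopy fibre of $U(2)\to V_{5,2}$.

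The Stiefel manifold $V_{5,2}$ is $2$--connected, and $\pi_3(V_{5,2})$ is generated by $v\mapsto(v,e_5)$, for $v\in S^3\subset\R^4$. In quaternionic notation $SU(2)$ maps to $V_{5,2}$ by $v\mapsto(v,jv)$, which is homotopic to this generator. Hence $P$ is connected, $\pi_1P=\Z$ and $\pi_2P=0$. Over $S^2$ the only obstruction to a section is therefore $c_1$, and any two sections are homotopic.
\end{proof}

The next proposition moves a sphere into $S^5$ in a way which involves no choice.

\begin{Prop}\label{complete}
Let $V$ be a simply connected Liouville $6$--domain, homotopic to a flexible Weinstein domain, with $c_1(V)=0$ and $H^3(V)=0$. Let $\Lambda\subset\del V$ be a Legendrian sphere whose class in $H_2(V)$ is primitive. Then:
\begin{enumerate}
\item There is a loose link of spheres $S$ in $\del V\setminus\Lambda$ whose components form a basis of $H_2(V)$.
\item For any such $S$, the domain $V\cup h_S$ is homotopic to the standard ball.
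\item The Legendrian isotopy class of $\Lambda$ in $\del(V\cup h_S)\cong S^5$ depends neither on $S$ nor on the identification with $S^5$.
\end{enumerate}
\end{Prop}

\begin{proof}
The hypotheses imply that $H_3(V)=0$, that $H_2(V)$ is free, that $\del V$ is simply connected and that $H_2(\del V)\cong H_2(V)$. Let $L\subset\del V$ be a link of $j$ spheres whose classes are part of a basis. Its complement is simply connected. In the exact sequence
$$H_3(\del V)\to\Z^j\to H_2(\del V\setminus L)\to H_2(\del V)\to0,$$
the first map is onto by Poincar\'e duality. Thus
\begin{equation}\label{pi2}
\pi_2(\del V\setminus L)\cong H_2(V).
\end{equation}
Taking $L=\Lambda$ and using Lemma \ref{loose} gives (1). The domain $V\cup h_S$ is flexible and contractible, with simply connected boundary. So (2) follows from the smooth and Weinstein $h$--cobordism theorems \cite[Chapter 14]{CE}.

For (3), the identification is irrelevant because $\Lambda$ lies in a standard contact ball, and any two contact embeddings of that ball are isotopic \cite[Section 2.6]{Gei}.

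Replace a component $S_i$ by a loose realisation of a smooth slide of $S_i$ over another component $S_j$. After the handle along $S_j$ is attached, the old and the new sphere are smoothly isotopic away from $\Lambda$ and the remaining components. They are Legendrian isotopic there by Lemma \ref{loose}. So such a slide does not change the class of $\Lambda$ in $S^5$.

Given two links $S$ and $S'$, we may therefore assume that $[S_i]=[S_i']$ for $1\leq i\leq r$, where $r$ is the rank of $H_2(V)$, and that $[S_r]=[\Lambda]$. For each $i\leq r$, the classes of $\Lambda,S_1,\dots,S_{i-1}$ are part of a basis. Suppose that the first $i-1$ components of the two links agree. By \eqref{pi2}, the spheres $S_i$ and $S_i'$ are homotopic, hence smoothly isotopic, in the complement of $\Lambda\cup S_1\cup\dots\cup S_{i-1}$. By induction $S$ and $S'$ are smoothly isotopic in $\del V\setminus\Lambda$. They are Legendrian isotopic there by Lemma \ref{loose}, which proves (3).
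\end{proof}

Finally we recall how several critical handles are combined into one.

\begin{Thm}[Lazarev \cite{Laz1,Laz2}]\label{laz}
Let $X$ be obtained from a subcritical $6$--domain by attaching $3$--handles along spheres $L_1,\dots,L_m$, with cocores $D_1,\dots,D_m$. Join $L_1$ to each of the other spheres by a framed isotropic arc. Then $L_2,\dots,L_m$ can be slid over the first handle, by a fixed local procedure along these arcs, so that they form a loose link. Consequently $X$ is homotopic to $V\cup h_\Lambda$ with $V$ flexible. The cocore of $h_\Lambda$ is a boundary connected sum $D_1\natural\cdots\natural D_m$ along isotropic arcs.
\end{Thm}

Here the slid link is loose after $L_1$ is forgotten. If the $D_i$ are graded, the new cocore represents $D_1\oplus D_2[s_2]\oplus\dots\oplus D_m[s_m]$. The framings of an arc form a torsor over $\Z$, and changing the framing by one changes the corresponding $s_i$ by one.

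Suppose that $X$ is simply connected. By the $h$--principle for subcritical isotropic embeddings \cite[Chapter 7]{CE}, the system of framed arcs is then determined up to isotopy by the integers $s_i$. We always take $s_i=0$.

\section{The spheres $\Lambda_w$ and their relation to Legendrian isotopy}\label{spheres}

\subsection{A flat surface bundle}

Let $\Fr$ be the free group on $x$ and $y$. Mihailova's subgroup is
$$H=\{(g,g')\in\Fr\times\Fr\mid g=g'\text{ in }G\}.$$
It is generated by $(x,x)$, $(y,y)$ and the $(1,R_j)$. It contains $(1,w)$ exactly when $w=1$ in $G$.

We embed $\Fr$ in $SL_2(\Z)$ as a Schottky group. Send $x$ to $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Send $y$ to a high power of a hyperbolic matrix whose two fixed points lie inside one fundamental interval for the action of $x$ on $\R P^1$. The resulting action on $\Z^2$ has two properties.
\begin{enumerate}
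\item[(A1)] The endomorphism $x-1$ is invertible.
\item[(A2)] No nontrivial element of $\Fr$ has eigenvalue $\pm1$.
\end{enumerate}

Let $F$ be a surface of genus two with one boundary component. Choose disjoint one-holed tori $T,T'$ in its interior. They give a splitting
$$H_1(F,\del F)=H_1(F)=\Z^2\oplus\Z^2.$$
Take the four standard arcs cutting $F$ into a disc, two for each torus, and slide an arc of the first pair over an arc of the second. We obtain arcs $\gamma_1,\dots,\gamma_4$ which cut $F$ into a disc and satisfy:
\begin{enumerate}
\item[(A3)] Both components of $[\gamma_1]$ are nonzero. Each of $[\gamma_2],[\gamma_3],[\gamma_4]$ has a zero component.
\end{enumerate}
Choose a Weinstein structure on $F$, with Liouville form $\beta$, whose cocores are these arcs. Let $\wh F$ be its completion and $r\geq1$ the Liouville coordinate on the end.

Represent the matrices $x$ and $y$ by area-preserving diffeomorphisms supported in the interior of $T$. After composing with symplectic isotopies of suitable flux, we may assume that they are exact. Do the same in $T'$. This gives an action $g\mapsto\psi_g$ of $\Fr\times\Fr$ on $\wh F$ with
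$$\psi_g^*\beta=\beta+df_g,$$
where $f_g$ is supported in the interior of $F$.

Give $\wh F$ a framing which restricts on $T$ and $T'$ to that of a flat torus. Its winding number vanishes on every nonseparating simple closed curve in either torus. Hence each $\psi_g$ preserves it up to a compactly supported homotopy, unique up to homotopy. The action therefore lifts to graded arcs. We fix gradings of the $\gamma_i$.

Let $\Sigma$ be a closed hyperbolic surface of genus $k+2$. Its fundamental group $\pi$ surjects onto a free group of rank $k+2$, so there is a surjection $\mu\colon\pi\to H$. Set
$$\wh W=(T^*\wt\Sigma\times\wh F)/\pi,$$
where $u\in\pi$ acts on the second factor by $\psi_{\mu(u)}$. The product symplectic form descends to $\wh W$. The framing of $\wh F$ and the usual complex volume form of $T^*\Sigma$ trivialise its canonical bundle. By (A1) the coinvariants of $H$ acting on $H^1(F)$ vanish. Hence
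\begin{equation}\label{H3}
c_1(\wh W)=0,\qquad H^3(\wh W)=H^2(\Sigma;H^1(F))=0.
\end{equation}

Write $(q,p)$ for a point of $T^*\wt\Sigma$ and $z$ for a point of $\wh F$. Consider functions $\chi$ on $\wt\Sigma\times\wh F$, supported in $\wt\Sigma\times F$, with
$$\chi(uq,\psi_{\mu(u)}z)+f_{\mu(u)}(z)=\chi(q,z)\qquad\text{for all }u\in\pi.$$
They form a convex set. By a partition of unity on $\Sigma$ they exist, and they can be prescribed over finitely many small discs with disjoint projections to $\Sigma$. For each such $\chi$, the form
$$\lambda=p\,dq+\beta+d\chi$$
descends to a Liouville form on $\wh W$.

Let $h$ be an exhausting function on $\wh F$ which vanishes on $F$ and, on the end, is a function of $r$ with $h'(r)>0$ for $r>1$. Put
$$K=|p|^2/C^2+h(z),\qquad W=\{K\leq1\}.$$
The Liouville field is the sum of $(p+\del_q\chi)\cdot\del_p$ and the Liouville field of the fibre. It is transverse to $\del W$ as soon as $C>\max|\del_q\chi|$. Indeed at a point of $\del W$, either $z\in F$ and $|p|=C$, or $\chi$ vanishes nearby and $h'>0$. So $W$ is a Liouville domain.

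\subsection{Definition of $\Lambda_w$}\label{definition}

Fix two nearby points $q_0\neq q_1$ of $\wt\Sigma$. We use the same letters for their images in $\Sigma$. Given a word $w$, write $\psi_w$ for $\psi_{(1,w)}$. Choose $\chi$ independent of $q$ near each of the two points, so that the Liouville form of the fibre is $\beta$ near $q_0$ and $(\psi_w)_*\beta$ near $q_1$. Then $\lambda$ vanishes on the eight disjoint graded Lagrangians
$$D_i=T^*_{q_0}\wt\Sigma\times\gamma_i,\qquad D_{4+i}=T^*_{q_1}\wt\Sigma\times\psi_w(\gamma_i),\qquad 1\leq i\leq4.$$
We regard them as discs in $W$.

Let $v$ be a vector field on $\Sigma$ which vanishes at $q_0$ and $q_1$, with negative definite derivative there. For small $\epsilon>0$ put
$$\lambda_v=\lambda-\epsilon\,d\langle p,v\rangle .$$
This form is homotopic to $\lambda$ through Liouville forms vanishing on the $D_i$. Its Liouville field $Z$ projects to $\epsilon v$ on $\Sigma$. Over neighbourhoods of $q_0$ and $q_1$ it is a product, and each $D_i$ is the cocore of a $3$--handle, namely the product of a $2$--handle of $T^*\Sigma$ with a $1$--handle of $F$.

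Removing these eight handles leaves a Liouville domain $W_0$ with a Legendrian attaching link. The choices of $\chi$ and $v$ form convex sets. So this pair depends only on $w$, up to deformation.

\begin{Lem}\label{subcritical}
The domain $W_0$ is homotopic to a subcritical Weinstein domain.
\end{Lem}

\begin{proof}
Let $m$ be a Morse function on $\Sigma$ whose local maxima are $q_0$ and $q_1$, and take $v=\nabla m$. Choose $\chi$ to vanish near one lift of each of the other critical points. Let $\phi$ be a function on the $\wh F$--bundle over $\Sigma$ which equals $r$ on the end. Near each critical point of $m$, require it to be the Morse function of the Weinstein structure of the fibre. For small $\epsilon$ and any $c>0$ we have
$$Z(m+c|p|^2)\geq\epsilon|\nabla m|^2+c|p|^2-2c|\del_q\chi|^2.$$
Now $\del_q\chi$ vanishes near the critical points of $m$. For small $c$, the right side therefore has a positive lower bound away from these points. Near them the whole structure is a product.

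It follows that $m+c|p|^2+\delta\phi$ is an exhausting Lyapunov function for $Z$ when $\delta>0$ is small. Its critical points are the pairs consisting of a critical point of $m$ and a critical point of the fibre, and the indices add. There are eight of index $3$, and their cocores are the $D_i$.
\end{proof}

We now produce a sphere in three steps.

\emph{Step 1.} Fix a finite generating set of $\pi_1(\wh W)$, independent of $w$. Attach $2$--handles to $W$ along isotropic circles in these classes, disjoint from the $\del D_i$. Use the framings for which the trivialisation of the canonical bundle extends. The $\del D_i$ have codimension $3$, so the subcritical $h$--principle shows that these framed circles are unique up to isotopy in their complement. The resulting domain $W'$ is simply connected. By \eqref{H3} it has $c_1=0$ and $H^3=0$.

\emph{Step 2.} By Lemma \ref{subcritical}, Theorem \ref{laz} applies to $W'$ and the graded discs $D_i$. We obtain $W'\simeq V\cup h_\Lambda$, with $V$ flexible and with cocore $E=D_1\natural\cdots\natural D_8$. The domain $V$ is simply connected and $c_1(V)=0$. Since $H_3(W')=0$, we have $H_3(V)=0$ and an exact sequence
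$$0\to\Z\,[\Lambda]\to H_2(V)\to H_2(W')\to0.$$
The last group is free. Hence $H^3(V)=0$ and $[\Lambda]$ is primitive.

\emph{Step 3.} Apply Proposition \ref{complete} to $(V,\Lambda)$.

\begin{defn}
The Legendrian sphere in $\R^5\subset S^5$ obtained in this way is $\Lambda_w$.
\end{defn}

None of the three steps depends on its choices. Thus the Legendrian isotopy class of $\Lambda_w$ is unchanged under any deformation of the Liouville form on $\wh W$ together with its eight ordered and graded cocores.

\subsection{Proof of Theorem \ref{yes}}

\begin{proof}
Suppose that $w=1$ in $G$. Then $(1,w)=\mu(u)$ for some $u\in\pi$. Choose a path $q(t)$ in $\wt\Sigma$ from $q_1$ to $uq_1$ which avoids the orbit of $q_0$. Choose families $\chi_t$ and $v_t$ as in Section \ref{definition}, with $q(t)$ in place of $q_1$. We take $C$ large and $\epsilon$ small, uniformly in $t$.

This is a deformation of the Liouville form. Its cocores are $D_1,\dots,D_4$ and the graded discs
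$$T^*_{q(t)}\wt\Sigma\times\psi_w(\gamma_i),\qquad1\leq i\leq4.$$
The two groups of discs remain disjoint because they lie over different points of $\Sigma$. At the end of the path, the moving discs are
$$T^*_{uq_1}\wt\Sigma\times\psi_{\mu(u)}(\gamma_i)=u\cdot\bigl(T^*_{q_1}\wt\Sigma\times\gamma_i\bigr),$$
and this equality respects gradings. By equivariance the Liouville form of the fibre near $q_1$ is now $\beta$. In the quotient $\wh W$ we have reached the data of the empty word. Hence $\Lambda_w$ is Legendrian isotopic to $\Lambda_1$.
\end{proof}

\section{Properties}\label{properties}

In this section we compute with the form $\lambda$ on $W$, whose Reeb dynamics is explicit. By (F2) and (F3), applied to $V\cup h_S\cup h_\Lambda\simeq W'\cup h_S$, there is an isomorphism of unital rings
\begin{equation}\label{ring}
LCH(\Lambda_w)\cong A_w:=\bigoplus_{i,j=1}^8HW(D_i,D_j),
\end{equation}
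where the right side is computed in $W$. In particular $\pi_1(W)$ is available for studying this ring, although it was killed in the construction of $\Lambda_w$.

\subsection{Isomorphisms between the cocores}

\begin{Lem}\label{dynamics}
No closed Reeb orbit of $\del W$ is contractible in $W$. No Reeb chord of $\del D_i$ is trivial in $\pi_1(W,D_i)$.
\end{Lem}

\begin{proof}
Up to parametrisation, Reeb trajectories are the Hamiltonian trajectories of $K$, which do not depend on $\chi$. Lift one to the universal cover, which is a symplectic product.

If $p\neq0$, the lift projects to a nonconstant geodesic of the hyperbolic plane $\wt\Sigma$. It therefore meets each fibre over $\wt\Sigma$ at most once.

If $p=0$, the lift runs monotonically along a line covering the circle $\{h=1\}\subset\wh F$. So it is not closed. Our arcs are nontrivial in homology, so the two ends of a lifted arc lie on different such lines. Hence the trajectory meets each lift of $D_i$ at most once.
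\end{proof}

Write $\delta_i$ for the arc defining $D_i$. Thus $\delta_i=\gamma_i$ and $\delta_{4+i}=\psi_w(\gamma_i)$ for $1\leq i\leq4$.

\begin{Prop}\label{orbit}
Let $f\in HW(D_i,D_j)$ and $g\in HW(D_j,D_i)$ be homogeneous and inverse to each other. Then $[\delta_i]=\pm\eta[\delta_j]$ in $H_1(F)$ for some $\eta\in H$.
\end{Prop}

\begin{proof}
Lift a path in the homotopy class of $f$ to $T^*\wt\Sigma\times\wh F$, starting on the lift used to define $D_i$. It ends on a lift of $D_j$. The arc of this lift is $\psi_\eta(\delta_j)$ for some $\eta\in H$. We show that $[\delta_i]\equiv\pm\eta[\delta_j]$ modulo $\ell$ for every large integer $\ell$.

Let $F^\flat\to F$ be the regular cover with group $Q=H_1(F;\Z/\ell)$. Since $\del F$ is null-homologous, the boundary circles $c_a$ of $F^\flat$ are indexed by $a\in Q$. A lift of an arc $\delta$ joins $c_a$ to $c_{a+[\delta]}$ for some $a$. Each of our diffeomorphisms of $F$ has a unique lift which is the identity near $c_0$. This lift permutes the circles according to the linear action on $Q$.

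Let $\Sigma^\flat\to\Sigma$ be the finite cover given by the kernel of the action of $\pi$ on $Q$. The flat bundle over $T^*\Sigma^\flat$ whose fibre is the completion of $F^\flat$ gives a finite cover $W^\flat$ of $W$. Its monodromy fixes every $c_a$. Hence $W^\flat$ contains the closed $3$--manifolds $N_a=\Sigma^\flat\times c_a$.

Pull back the Floer data to $W^\flat$. Being homogeneous, $f$ and $g$ lift to inverse isomorphisms between a lift $D_i^\flat$ and a lift $D_j^\flat$. The arcs of these discs cover $\delta_i$ and $\psi_\eta(\delta_j)$. By Lemmas \ref{dynamics} and \ref{classes}, the two discs have the same intersection number modulo $2$ with each $N_a$. For large $\ell$ this number is $1$ exactly when $c_a$ contains an end of the arc. Therefore
$$\{a,\ a+[\delta_i]\}=\{b,\ b+\eta[\delta_j]\}$$
for some $a,b\in Q$, which is the required congruence. Since $\eta$ does not depend on $\ell$, the proposition follows.
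\end{proof}

\begin{Cor}\label{alone}
If $w\neq1$ in $G$, there is no pair of inverse homogeneous isomorphisms between $D_1$ and $D_j$ for any $j\neq1$.
\end{Cor}

\begin{proof}
By Proposition \ref{orbit} and (A3), the only possibility is $j=5$. In that case $[\gamma_1]=\pm\eta\,(1,w)[\gamma_1]$ for some $\eta\in H$. Both components of $[\gamma_1]$ are nonzero, so (A2) gives $\eta\,(1,w)=1$. Then $(1,w)\in H$, and $w=1$ in $G$.
\end{proof}

\subsection{Behaviour of contact homology}

\begin{proof}[Proof of Theorem \ref{no}]
For the empty word we can take $\chi=0$ over a disc containing $q_0$ and $q_1$. Moving the base point inside this disc is an isotopy from $D_i$ to $D_{4+i}$ through Lagrangians on which $\lambda$ vanishes. Thus $A_1$ is the ring of $2\times2$ matrices over $\bigoplus_{i,j\leq4}HW(D_i,D_j)$. The two off-diagonal matrix units satisfy $ab+ba=1$. By \eqref{ring} and Theorem \ref{yes}, the equation has a solution in $LCH(\Lambda_w)$ whenever $w=1$ in $G$.

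Now suppose that $w\neq1$ in $G$. By Lemma \ref{dynamics}, the summand of the trivial class in $HW(D_i,D_i)$ is $\Z/2$, generated by the unit. Let $\varepsilon_i$ be the projection onto it. Define
$$\tau\colon A_w\to\Z/2,\qquad\tau\bigl((a_{ij})\bigr)=\varepsilon_1(a_{11}).$$
Then $\tau(1)=1$. We claim that $\tau(ab)=\tau(ba)$ for all $a$ and $b$.

It is enough to consider homogeneous elements $f\in HW(D_1,D_j)$ and $g\in HW(D_j,D_1)$ of inverse homotopy classes, since in every other case both sides vanish. We then have
$$g\circ f=c\cdot1_{D_1},\qquad f\circ g=c'\cdot1_{D_j},\qquad c,c'\in\Z/2.$$
Associativity gives $cf=c'f$. Hence $c=c'$, which is also true when $f=0$. This proves the claim for $j=1$. For $j\neq1$, Corollary \ref{alone} forces $c=c'=0$, and the claim holds again.

Consequently $\tau(ab+ba)=0$ for all $a,b\in A_w$. So $ab+ba\neq1$.
\end{proof}

\section{Applications and Remarks}\label{applications}

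\subsection{Undecidability}\label{effective}

Theorems \ref{yes} and \ref{no} combine as follows.

\begin{Cor}\label{equivalent}
The following are equivalent.
\begin{enumerate}
\item $w=1$ in $G$.
\item $\Lambda_w$ is Legendrian isotopic to $\Lambda_1$.
\item $\Lambda_w\prec\Lambda_1$.
\item There is an exact Lagrangian cobordism from $\Lambda_w$ to $\Lambda_1$.
\item There is a unital ring homomorphism $LCH(\Lambda_1)\to LCH(\Lambda_w)$.
\end{enumerate}
\end{Cor}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is Theorem \ref{yes}. The implication $(2)\Rightarrow(3)$ is \cite[Theorem 1.2]{Cha}, whose proof is valid in every dimension. The implication $(3)\Rightarrow(4)$ holds by definition, and $(4)\Rightarrow(5)$ is (F1). A unital homomorphism carries a solution of $ab+ba=1$ to a solution, so Theorem \ref{no} gives $(5)\Rightarrow(1)$.
\end{proof}

It remains to see that $\Lambda_w$ can be computed from $w$. Call a smooth map or form on a compact manifold \emph{computable} if it and its derivatives can be evaluated to any prescribed accuracy. The input in Theorem \ref{main} is a computable Legendrian embedding.

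The isotopy class of such an embedding is determined by a sufficiently good finite approximation. From the embedding one can therefore compute the usual finite descriptions, such as a triangulated generic front, and the theorem holds for those as well. For knots one recovers the diagrams to which the algorithm of \cite{DP} applies.

\begin{Lem}\label{computable}
There is an algorithm which, given $w$, produces a computable embedding representing $\Lambda_w$.
\end{Lem}

\begin{proof}
The form $\beta$, the generators of the action $\psi$ and the surface $\Sigma$ are fixed once and for all, and can be chosen computable. The form $\lambda_v$ is obtained from them and $w$ by composition and partitions of unity. Attaching, removing and sliding handles, and stabilising a sphere to make it loose, are explicit operations. They require only the integration of vector fields.

The remaining data are the framed isotropic circles and arcs, a Legendrian link representing a basis of $H_2(V)$ (which we then stabilise), and the contactomorphism to $S^5$. Each is an isotropic or contact embedding of a compact manifold. Each is known to exist, and we find it by a search.

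Suppose that an embedding satisfies the required equation approximately. Using a tubular neighbourhood and a cut-off, modify the ambient contact form so that the equation holds exactly. If the segment between the two forms consists of contact forms, Gray's flow corrects the embedding to a computable exact solution. This condition is a strict inequality on a compact set, so it can be verified in finite time when it holds. It does hold for all sufficiently good approximations of a true solution.

The side conditions concern disjointness, homotopy and homology classes, and Maslov indices. They are open, and can also be verified in finite time. Running these tests in parallel over a dense sequence of computable maps and tubular neighbourhoods therefore terminates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{computable} and Corollary \ref{equivalent}, an algorithm for any of the three questions would solve the word problem in $G$.

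For $n\geq3$, let $\Lambda_w'\cong S^2\times S^{n-2}$ be the Legendrian submanifold of $\R^{2n+1}$ obtained by spinning the front of $\Lambda_w$ along $S^{n-2}$. Spinning is explicit and preserves Legendrian isotopy. By \cite{DRG1}, the Chekanov--Eliashberg algebra of a Legendrian is a retract of that of its spin. So there are unital homomorphisms in both directions between $LCH(\Lambda_w)$ and $LCH(\Lambda_w')$. Theorems \ref{yes} and \ref{no}, and with them Corollary \ref{equivalent}, therefore hold for the family $\Lambda'_w$.
\end{proof}

\subsection{Concluding Remarks}

Theorem \ref{main} shows that Legendrian $2$--spheres have no complete invariant whose values can be computed and compared. For contact homology itself, Corollary \ref{equivalent} gives the following.

\begin{Cor}
No algorithm decides whether two Legendrian spheres in $\R^5$ have isomorphic contact homology rings. None decides whether their Chekanov--Eliashberg algebras over $\Z/2$ are quasi-isomorphic, or whether they are stable tame isomorphic.
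\end{Cor}

\begin{proof}
For the pair $(\Lambda_w,\Lambda_1)$, each of these conditions follows from condition (2) of Corollary \ref{equivalent} and implies condition (5).
\end{proof}

\begin{Rem}
The construction shows where the dimension enters. The base $\Sigma$ needs dimension at least two for its fundamental group to surject onto a nonabelian free group. The fibre $F$ needs dimension at least two to carry an action of $\Fr\times\Fr$. So $W$ has dimension at least six. In dimension four the base would be a circle and the monodromy group cyclic, which is consistent with \cite{DP}.
\end{Rem}

\begin{Rem}
The sphere $\Lambda_1$ is not the standard unknot, because the equation $ab+ba=1$ prevents it from having an augmentation. Nor is it loose, because $LCH(\Lambda_1)\neq0$. We do not know whether the standard Legendrian $2$--sphere, or the loose one, can be recognised by an algorithm.
\end{Rem}

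\begin{thebibliography}{99}

\bibitem{Abo} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

\bibitem{BEE} F. Bourgeois, T. Ekholm and Y. Eliashberg, \emph{Effect of Legendrian surgery}, Geom. Topol. 16 (2012).

\bibitem{Cha} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem{Cha2} B. Chantraine, \emph{Lagrangian concordance is not a symmetric relation}, Quantum Topol. 6 (2015).

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{DRG1} G. Dimitroglou Rizell and R. Golovko, \emph{Estimating the number of Reeb chords using a linear representation of the characteristic algebra}, Algebr. Geom. Topol. 15 (2015).

\bibitem{DRG2} G. Dimitroglou Rizell and R. Golovko, \emph{Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots}, preprint (2024).

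\bibitem{DP} I. Dynnikov and M. Prasolov, \emph{An algorithm for comparing Legendrian knots}, arXiv:2309.05087.

\bibitem{Ekh} T. Ekholm, \emph{Rational symplectic field theory over $\Z_2$ for exact Lagrangian cobordisms}, J. Eur. Math. Soc. 10 (2008).

\bibitem{EHK} T. Ekholm, K. Honda and T. K\'alm\'an, \emph{Legendrian knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. 18 (2016).

\bibitem{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).

\bibitem{GPS1} S. Ganatra, J. Pardon and V. Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES 131 (2020).

\bibitem{GPS2} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem{Gei} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

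\bibitem{Hae} A. Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. 36 (1961).

\bibitem{KR} M. Kegel and Q. Ren, \emph{Deciding strong quasipositivity and quasipositivity}, arXiv:2609.17341.

\bibitem{Laz1} O. Lazarev, \emph{Simplifying Weinstein Morse functions}, Geom. Topol. 24 (2020).

\bibitem{Laz2} O. Lazarev, \emph{Geometric and algebraic presentations of Weinstein domains}, arXiv:1910.01101.

\bibitem{LT} E. Liberman and M. Teicher, \emph{The Hurwitz equivalence problem is undecidable}, preprint (2005).

\bibitem{MT} T. Mark and B. Tosun, \emph{Fillable contact structures from positive surgery}, arXiv:2301.10122.

\bibitem{McL} M. McLean, \emph{Computability and the growth rate of symplectic homology}, arXiv:1109.4466.

\bibitem{Mih} K. A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958).

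\bibitem{Mur} E. Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem{Rot} J. Rotman, \emph{An introduction to the theory of groups}, fourth edition, Springer, 1995, Chapters 11 and 12.

\bibitem{Sei} P. Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006, International Press, 2008.

\end{thebibliography}

\end{document}
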